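\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\F}{\mathbf F}\newcommand{\Z}{\mathbf Z}
\newcommand{\PP}{\mathbf P}\newcommand{\A}{\mathbf A}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cet}{c_{\mathrm{et}}}\newcommand{\sn}{\mathrm{sn}}
\newcommand{\Sq}{\mathrm{Sq}}\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\hyp}{hyp}\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Isom}{Isom}
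\DeclareMathOperator{\trace}{trace}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\begin{document}

\title{A relative index theorem for central $L$-values (mod squares)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Abdurrahman and Venkatesh proved, under several restrictions, that an \'etale
Chern number gives the square class of the central $L$-value of an unramified
symplectic local system on a curve over a finite field. We prove a formula of
this kind for self-dual perverse sheaves on any projective scheme over a finite
field. It computes the change in the central value when a symplectic or special
orthogonal tensor factor is altered on an open set. There is no restriction on
dimension, singularities, wild ramification or monodromy.
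\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper studies how the square class of a central $L$-value changes when the
coefficient sheaf is altered.

Let $k$ be a finite field of order $q$ and characteristic $p$, and let $\ell$ be
a finite field of characteristic different from $2$ and $p$. Write
$\ell^\times/2$ for its group of square classes. For a smooth projective curve
$X$ over $k$ and $\rho:\pi_1(X)\to\Sp_{2r}(\ell)$, Abdurrahman and Venkatesh
\cite{AV} proposed the formula
\begin{equation}\label{AVformula}
L(X,\rho,q^{-1/2})=\trace_X(\rho^*\cet)\in\ell^\times/2,
\end{equation}
where $\cet\in H^3(\Sp_{2r}(\ell),\ell^\times/2)$ is Soul\'e's \'etale Chern
class. They proved it when $\rho$ is geometrically surjective,
$\#\ell\equiv\pm1$ and $q\equiv1$ modulo $8$, and $q$ is a square in the prime
field of $\ell$ and is prime to $\#\Sp_{2r}(\ell)$.

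We allow $X$ to be any projective scheme over $k$. Call a perverse sheaf $\cK$
of $\ell$-vector spaces \emph{symmetric} if it is given a perfect symmetric
pairing into the dualizing complex. An example is $\rho(\frac12)[1]$ above. Let
$L^*(X,\cK)\in\ell^\times/2$ be the square class of the central value of its
$L$-function; \eqref{Lstar} extends the definition to the case where Frobenius
has the eigenvalue $1$.

\begin{quote}
{\bf Theorem} (Theorem \ref{main} below). Let $\cK,\cK'$ be symmetric perverse
sheaves on $X$. Suppose that on an open subset $U$ they have the form
$\cF\otimes\rho$ and $\cF\otimes\rho'$, where $\cF$ is a self-dual perverse
sheaf and $\rho,\rho'$ are self-dual local systems of the same rank. Suppose
that $(\cK,\rho)$ and $(\cK',\rho')$ are identified near $X-U$.
\begin{itemize}
\item[(a)] If $\rho,\rho'$ are symplectic, then
$$L^*(X,\cK')/L^*(X,\cK)=\langle\cet(\rho',\rho),cc_1\cF\rangle .$$
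\item[(b)] If they are orthogonal and their determinants are identified, then
$$L^*(X,\cK')/L^*(X,\cK)=\langle\sn(\rho',\rho),cc_0\cF\rangle\cdot
q^{\langle w_2(\rho',\rho),cc_1\cF\rangle}.$$
\end{itemize}
\end{quote}

Here $cc_i\cF\in CH_i(U)$ is a component of Saito's characteristic class. The
classes paired with it are compactly supported forms of the differences of the
\'etale Chern classes, spinor norms and Stiefel--Whitney classes of $\rho'$ and
$\rho$. When $p=2$ the factors involving $cc_1$ are omitted.

Three cases are worked out in \S\ref{corollaries}.
\begin{itemize}
\item If $\cF$ is any perverse sheaf on $X$ with a perfect skew pairing and
$\rho:\pi_1(X)\to\Sp_{2r}(\ell)$, then
$$L^*(X,\cF\otimes\rho)=\langle\rho^*\cet,cc_1\cF\rangle .$$
For $\cF=\ell(\frac12)[1]$ on a curve this is \eqref{AVformula}, with no
hypothesis beyond $\sqrt q\in\ell$.
\item Let $U$ be smooth of odd dimension $n$, and let $\rho,\rho'$ be symplectic
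with the same, arbitrarily wild, ramification along $X-U$. Then their central
values differ by the integral of $\cet(\rho',\rho)\,c_{n-1}(U)$.
\item On a smooth projective variety of even dimension $n$, the central value of
a special orthogonal local system differs from that of the constant one by its
spinor norm evaluated on $c_n(X)$.
\end{itemize}

\subsection{The idea of the proof}

Up to elementary factors, $L^*$ is the spinor norm of Frobenius on cohomology,
which is a component of the Stiefel--Whitney class $w_2$. For $p$ odd we compute
the change in the whole of $w_2$, over any perfect field
(Theorem \ref{general}).

As in Laumon's proof of the product formula \cite{La}, we tensor with an
Artin--Schreier sheaf $\cL_\psi(r\phi)$. For $r$ near $0$ we recover the original
cohomology, and for $r$ near $\infty$ the cohomology concentrates at the critical
points of $\phi$. The difficulty is that duality exchanges $r$ and $-r$, so the
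deformation is not self-dual. In the usual one-parameter family $w_2$ is lost.

We use instead the functions $r_1f_1+r_2f_2$, where $f_1,f_2$ are two pencils
\emph{conjugate over a quadratic extension} of an auxiliary field. The class $a$
of the involution $r\mapsto-r$ then satisfies $a^2\ne0$, and $w_2$ survives as
the coefficient of $a^2$ in a class $w_4$. As $(r_1:r_2)$ varies, the critical
points sweep out a curve which represents $cc_1\cF$ modulo $2$. In the setting of
\eqref{AVformula} this curve is $X$ itself, which explains the right-hand side.

\subsection{Discussion}

\subsubsection{Earlier work}
Formula \eqref{AVformula}, and the use of the spinor norm in place of the
central value, come from \cite{AV}. That paper also suggests that in the
ramified case the defect in \eqref{AVformula} should be local. Our theorem shows
that it depends only on the germ at the boundary, in every dimension. We do not
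use the results of \cite{AV} on Reidemeister torsion or on moduli spaces.

The analogue for $\varepsilon$-factors, with $U=X$, is the twist formula
conjectured by Kato and Saito. It was proved by Umezaki, Yang and Zhao
\cite{UYZ} and extended by Guignard \cite{Gu}, and it involves only $cc_0$. For
Euler characteristics, dependence on the boundary alone is a theorem of Deligne
\cite{Il1}. Saito \cite{Sa2} studied $w_2$ of cohomology with constant
coefficients, and Elsenhans and Jahnel \cite{EJ} studied square classes of zeta
values in even dimension.

\subsubsection{Sources of the method}
Besides \cite{La}, we rely on the theory of Beilinson \cite{Be} and Saito
\cite{Sa1}. The recent preprint \cite{Sig} applies stationary phase to symplectic
local systems in order to compute the determinant of the intersection pairing,
which belongs to $w_1$. Our use of an involution together with a pair of
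one-forms is modelled on Real $K$-theory \cite{At} and on \cite{AD}.

\subsubsection{What is not proved}
The theorem compares two sheaves. It gives an absolute formula when one of them
is hyperbolic, but it does not evaluate the contribution of a general boundary.
We also do not treat orthogonal factors with different determinants, or number
fields.

\subsection{Notation}

Cohomology is absolute \'etale cohomology, with coefficients $\F_2$ unless others
are shown. For $j:U\hookrightarrow X$ we put $H^*_c(U)=H^*(X,j_!\F_2)$.

Let $\Lambda$ be an algebraic closure of $\ell$ and $\sigma$ its Frobenius over
$\ell$. We write $\HH^*(Y)$ for equivariant cohomology with respect to the
trivial action of the infinite cyclic group $\langle\sigma\rangle$. Identify
$H^1(\langle\sigma\rangle)$ with $\ell^\times/2=\{0,\epsilon\}$, so that
$$\HH^n(Y)=H^n(Y)\oplus H^{n-1}(Y,\ell^\times/2).$$
We call the second summand the $\epsilon$-component. Let $\nu\in\ell^\times/2$ be
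the class of $-1$. Then $\epsilon^2=\epsilon\nu=\nu^2=0$.

Put $\Delta=\langle\sigma\rangle\times\langle\iota\rangle$, with $\iota$ of order
two. If $\Delta$ acts trivially on $Y$, then $H^*_\Delta(Y)=\HH^*(Y)[a]$ with $a$
in degree one. On equivariant sheaves of $\Lambda$-modules, $\sigma$ always acts
semilinearly. Sheaves over $\ell$ are viewed in this way by extending scalars.
``ULA'' means universally locally acyclic.

\section{Characteristic classes}

\subsection{Stiefel--Whitney classes}\label{SW}

The group $\mathrm O_n(\Lambda)\rtimes\langle\sigma\rangle$ acts on the standard
quadratic bundle over $\mathrm{Spec}\,\Lambda$. So the universal classes
$w_i\in H^i(B\mathrm O_{n,\ell})$ of \cite{Ja} define classes $w_i(E)$ for every
equivariant orthogonal $\Lambda$-local system $E$. Chern classes modulo $2$ are
defined in the same way. By definition \cite{AV,So}, $\rho^*\cet$ is the
$\epsilon$-component of $c_2(\rho)$.

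We use the following standard properties \cite{Ja,EKV}. The Whitney formula
holds, and universal identities can be checked on sums of lines. If $J\subset E$
is isotropic and $\hyp J=J\oplus J^\vee$, then $w(E)=w(J^\perp/J)\,w(\hyp J)$.
Hence $w$ is defined on the Grothendieck--Witt group $GW$, in which
$[E]=[J^\perp/J]+[\hyp J]$. After forgetting $\sigma$ we have $w(\hyp J)=c(J)$
and $w_i(E)^2=c_i(E)$.

Let the spinor norm $\sn$ send the reflection in $x$ to $\langle x,x\rangle$. For
a representation $E$ over $\ell$, the two components of $w_1(E)$ are $\det E$
and $\disc E$. The $\epsilon$-component of $w_2(E)$ is the character
$g\mapsto\sn(g)(\disc E)^{(1-\det g)/2}$, as the Whitney formula shows on
reflections. Thus, for $\Theta=E'-E$,
\begin{equation}\label{w2sn}
w_1(\Theta)=0\ \Longrightarrow\ \text{the $\epsilon$-component of $w_2(\Theta)$ is }
\sn(E')/\sn(E).
\end{equation}

Let $I(E)$ be $E\oplus E$ with the quadratic form
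$(x,y)\mapsto\langle x,y\rangle$ and with $\iota$ exchanging the summands.

\begin{Lemma}\label{double}
Let $\Theta\in GW$ have rank $0$, and write $w_i=w_i(\Theta)$. Then
$w_2(I\Theta)=w_1^2+(a+\nu)w_1$. If $w_1=0$, then
$$w_4(I\Theta)=w_2^2+(a+\nu)\Sq^1w_2+a^2w_2 .$$
\end{Lemma}

\begin{proof}
Put $\beta=a+\nu$. If $E$ is a line with $w_1(E)=x$, then
$w(IE)=(1+x)(1+x+\beta)=1+\beta+y$, where $y=x(x+\beta)$. So
$w(I\Theta)=\sum_i e_i(1+\beta)^{-i}$, where $e_i$ is the $i$th elementary
symmetric function of the $y$'s, written as a polynomial in $\beta$ and the
$w$'s. We have $e_1=w_1^2+\beta w_1$ and
$e_2=w_2^2+\beta(w_1w_2+w_3)+\beta^2w_2$. Finally $w_1w_2+w_3=\Sq^1w_2$ and
$\beta^2=a^2$.
\end{proof}

\subsection{The cohomology of a symmetric sheaf}

Let $X$ be projective over a perfect field $k$. Let $\cB$ be a symmetric perverse
sheaf on $X_{\bar k}$, equivariant for a group $\Pi$ mapping to the absolute
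Galois group $G_k$. With $H^i=H^i(X_{\bar k},\cB)$, set
$$H(\cB)=[H^0]+\sum_{i>0}(-1)^i[\hyp H^i]\in GW(\Pi).$$

\begin{Lemma}\label{reduce}
If $\cJ\subset\cB$ is a stable isotropic subobject, then
$$H(\cB)=H(\cJ^\perp/\cJ)+\hyp[R\Gamma(X_{\bar k},\cJ)].$$
\end{Lemma}

\begin{proof}
The two sides agree in the Grothendieck group $K_0$ of representations. They also
agree in the Witt group. Indeed, $\cJ^\perp$ is Lagrangian in the orthogonal
difference of $\cB$ and $\cJ^\perp/\cJ$, and by the long exact sequence the image
of $H^0$ of a Lagrangian is Lagrangian. So the two sides differ by $\hyp y$,
where $y+y^\vee=0$ in $K_0$. Duality permutes a basis of $K_0$, so $y=x-x^\vee$
for some $x$. Hence $\hyp y=0$.
\end{proof}

\subsection{Classes of torsors}\label{torsors}

Let $\cG$ be a sheaf of groups on a topos $Y$ with enough points. The complex
$\F_2\otimes^L_{\F_2[\cG]}\F_2$ splits as $\F_2\oplus C(\cG)$. The stalks of
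$C(\cG)$ compute the reduced homology of the groups $\cG_y$; write $\cH_i\cG$ for
its homology sheaves. For a complex $A$ of $\F_2$-sheaves on $Y$, the classifying
topos has cohomology
\begin{equation}\label{BG}
H^n(B\cG,A)=\mathrm{Ext}^n_{\F_2[\cG]}(\F_2,A)=H^n(Y,A)\oplus\Hom(C(\cG),A[n]).
\end{equation}
A class $c$ in this group has a value $c(\cP)\in H^n(Y,A)$ on each $\cG$-torsor
$\cP$. The second summand consists of the \emph{reduced} classes, those which
vanish on the trivial torsor $\cG$.

\begin{Lemma}\label{primary}
Suppose $\cH_i\cG=0$ for $i=1,2,3$. Then each torsor $\cP$ has a class
$\gamma(\cP)\in H^4(Y,\cH_4\cG)$, natural in $Y$ and $\cG$, with the following
property. Let $A$ lie in degrees $\ge0$ and let $c\in H^n(B\cG,A)$. If $n\le3$,
then $c(\cP)=c(\cG)$. If $n=4$, then $c(\cP)-c(\cG)$ is the image of
$\gamma(\cP)$ under $\cH_4\cG\to\cH^0A\to A$, where the first map is given on
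stalks by restricting $c$ to $\cG_y$.
\end{Lemma}

\begin{proof}
The complex $C(\cG)$ lies in degrees $\le-4$. So the second summand of \eqref{BG}
vanishes for $n\le3$ and is $\Hom(\cH_4\cG,\cH^0A)$ for $n=4$. Take $\gamma$ to be
the class of the identity of $\cH_4\cG$.
\end{proof}

By \cite[Theorem 1.4]{FM}, the discrete groups $\SL_n(\Lambda)$, for $n\ge2$, and
$\Sp_{2r}(\Lambda)$ have the mod $2$ cohomology of $B\mathrm{SU}(n)$ and
$B\Sp(r)$. So their homology vanishes in degrees $1,2,3$, and $H_4=\F_2$ is dual
to $c_2$. By the K\"unneth formula, Lemma \ref{primary} applies whenever the
stalks of $\cG$ are finite products of these groups.

\subsection{Compact supports}\label{supports}

Let $G$ be a sheaf of groups on $U$. Let $j_!G\subset j_*G$ consist of the
sections with trivial germ at every point of $X-U$. Then $C(j_!G)=j_!C(G)$. By
\eqref{BG}, every reduced class in $H^n(BG,\F_2)$ has a \emph{unique} reduced lift
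to $H^n(B(j_!G),j_!\F_2)$. The lift takes values in $H^n_c(U)$ on
$j_!G$-torsors. By uniqueness, lifting commutes with products, with $\Sq^1$ and
with change of group. The same holds equivariantly.

\section{$L$-functions of symmetric perverse sheaves}

\subsection{The central value}

Let $k$ be finite and let $\cK$ be symmetric on $X$. Write $\mathrm F$ for the
geometric Frobenius on $H^i=H^i(X_{\bar k},\cK)$, and set
\begin{equation}\label{Lstar}
L^*(X,\cK)=2^{\dim H^0}\,\sn(-\mathrm F|H^0)\prod_{i>0}\det(-\mathrm F|H^i)
\in\ell^\times/2 .
\end{equation}
If $\mathrm F$ does not have the eigenvalue $1$, this is the square class of the
central value $\prod_i\det(1-\mathrm F|H^i)^{(-1)^{i+1}}$. That follows from
duality and from Zassenhaus' formula $\sn(g)=\det((1+g)/2)$, valid when $1+g$ is
invertible \cite{Za}. Since $\sn(-1)=\disc$, we also have, with $H=H(\cK)$,
\begin{equation}\label{Lsn}
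L^*(X,\cK)=2^{\mathrm{rank}\,H}\cdot\disc H\cdot\sn(\mathrm F|H).
\end{equation}
In particular $L^*(X,\hyp\cJ)=\det(-\mathrm F|R\Gamma(X_{\bar k},\cJ))$.

\subsection{Matched pairs}

Now let $k$ be any perfect field of characteristic $p$. A \emph{matched pair}
consists of symmetric perverse sheaves $\cK,\cK'$ on $X$ with the following data.
\begin{itemize}
\item[(i)] Isometries $\cK|_U=\cF\otimes\rho$ and $\cK'|_U=\cF\otimes\rho'$. Here
$\rho,\rho'$ are local systems of the same positive rank, with perfect pairings
into a rank one local system $\mu$. The sheaf $\cF$ is perverse, with a perfect
pairing into $\omega_U\otimes\mu^{-1}$, where $\omega_U$ is the dualizing complex.
\item[(ii)] An \'etale neighbourhood $X_1\to X$ of $X-U$, an isometry
$\theta:\rho\to\rho'$ over $X_1\times_XU$, and an extension of $1\otimes\theta$
to an isometry $\cK\to\cK'$ over $X_1$.
\end{itemize}
In the \emph{symplectic case} the pairings on $\rho,\rho'$ are alternating. In
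the \emph{orthogonal case} they are symmetric, $\mu$ is trivial, and we are given
an isometry $\det\rho\to\det\rho'$ on $U$ which pulls back to $\det\theta$.
Condition (ii) is empty when $U=X$. In rank one $\cK\simeq\cK'$ and everything
below is trivial, so we assume the rank is at least two.

Let $G$ be the sheaf of groups $\Sp(\rho)$ or $\SO(\rho)$. Consider the local
isometries $\rho\to\rho'$ which respect determinants and have germ $\theta$ along
$X-U$. They form a $j_!G$-torsor $\cP$ on $X$. Morphisms of perverse sheaves glue
\cite{BBD}, so sections of $\cP$ give isometries $\cK\to\cK'$.

The differences $c_2(\rho')-c_2(\rho)$ and $w_2(\rho')-w_2(\rho)$ are values of
reduced classes on $BG$. By \S\ref{supports} they give classes
$$c_2(\rho',\rho)\in\HH^4_c(U),\qquad w_2(\rho',\rho)\in\HH^2_c(U)$$
in the symplectic and orthogonal cases respectively. We denote their
$\epsilon$-components by $\cet(\rho',\rho)\in H^3_c(U,\ell^\times/2)$ and
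$\sn(\rho',\rho)\in H^1_c(U,\ell^\times/2)$.

\subsection{The characteristic class}

Embed $U$ as a closed subscheme of a smooth scheme $Y$. For a conical cycle $C$ on
$T^*Y$ put $cc(C)=c(T^*Y)\cap s(C)$, where $s$ is the Segre class. Applied to the
characteristic cycle $CC\cF$, this gives $cc\,\cF=\sum_i cc_i\cF\in CH_*(U)$,
which is independent of $Y$ \cite[Definition 6.7]{Sa1}. If $U$ is smooth and $\cF$
is a shifted local system of rank one, then $cc\,\cF\equiv c(U)$ modulo $2$.

For $p$ odd, integration over $z\in CH_i(U)$ gives
$\langle-,z\rangle:\HH^n_c(U)\to\HH^{n-2i}(k)$. For $k$ finite we identify
$H^1(k,\ell^\times/2)$ with $\ell^\times/2$. If $k$ is finite and $p=2$, the
pairing of $H^1_c(U,\ell^\times/2)$ with $CH_0(U)$ is still defined, by reciprocity
on curves. In that case we declare all pairings with $CH_1(U)$ to be trivial.

\subsection{The main theorem}

\begin{Theorem}\label{main}
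Let $(\cK,\cK')$ be a matched pair over a finite field of order $q$. Then
$H(\cK)$ and $H(\cK')$ have the same rank, discriminant and determinant, and
$$\frac{L^*(X,\cK')}{L^*(X,\cK)}=
\begin{cases}
\langle\cet(\rho',\rho),cc_1\cF\rangle&\text{(symplectic case)},\\[2pt]
\langle\sn(\rho',\rho),cc_0\cF\rangle\cdot
q^{\langle w_2(\rho',\rho),cc_1\cF\rangle}&\text{(orthogonal case)}.
\end{cases}$$
\end{Theorem}

The case $p=2$ is treated in \S\ref{char2}. For $p$ odd we prove more. Let
$\kappa\in H^1(k)$ be the class of $-1$. Let $e\in\HH^2(k)$ be the product of
$\epsilon$ with the class of $\#\ell$ in $k^\times/2$.

\begin{Theorem}\label{general}
Let $(\cK,\cK')$ be a matched pair over a perfect field $k$ of odd
characteristic. Then $\Theta=H(\cK')-H(\cK)$ has rank $0$ and $w_1(\Theta)=0$. In
$\HH^2(k)$,
$$w_2(\Theta)=
\begin{cases}
\langle c_2(\rho',\rho),cc_1\cF\rangle&\text{(symplectic case)},\\[2pt]
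\langle\delta,cc_0\cF\rangle+\langle\delta^2+\nu\Sq^1\delta+e\delta,cc_1\cF\rangle
&\text{(orthogonal case)},
\end{cases}$$
where $\delta=w_2(\rho',\rho)$.
\end{Theorem}

\begin{proof}[Deduction of Theorem \ref{main} for $p$ odd]
By \eqref{w2sn} and \eqref{Lsn}, the ratio is the $\epsilon$-component of
$w_2(\Theta)$. This settles the symplectic case.

In the orthogonal case write $\delta=w+\epsilon\,\sn(\rho',\rho)$ with
$w\in H^2_c(U)$. Then $\delta^2=w^2$ has no $\epsilon$-component, and
$\nu\Sq^1\delta+e\delta=\nu\Sq^1w+ew$. On a complete smooth curve over $k$, every
class in $H^2$ is the class of a line bundle, and so satisfies $\Sq^1w=\kappa w$.
The second term therefore contributes $(\nu\kappa+e)\langle w,cc_1\cF\rangle$. The
value of $\nu\kappa+e$ on Frobenius is the sign
$(-1)^{(q-1)(\#\ell-1)/4}\left(\frac{\#\ell}{q}\right)$. By quadratic reciprocity
this is $\left(\frac q{\#\ell}\right)$, the class of $q$ in $\ell^\times/2$.
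\end{proof}

\subsection{Consequences}\label{corollaries}

Here $k$ is finite.

\begin{Corollary}
Let $X$ be connected and projective, let $\cF$ be a perverse sheaf with a perfect
skew pairing into $\omega_X$, and let $\rho:\pi_1(X)\to\Sp_{2r}(\ell)$. Then
$L^*(X,\cF\otimes\rho)=\langle\rho^*\cet,cc_1\cF\rangle$.
\end{Corollary}

\begin{proof}
Compare $\rho$ with the trivial local system. The sheaf $\cF\otimes\ell^{2r}$ is
hyperbolic on $\cF^{r}$. Also $\det(-\mathrm F|R\Gamma(X_{\bar k},\cF))=1$,
because $H^i$ is dual to $H^{-i}$ and $H^0$ is symplectic.
\end{proof}

\begin{Corollary}
Let $U\subset X$ be smooth of odd dimension $n$. Let $\rho,\rho'$ be local systems
of rank $2r$ on $U$ with symplectic pairings into $\ell(n)$, identified on an
\'etale neighbourhood of $X-U$. Then
$$L^*(X,j_{!*}\rho'[n])/L^*(X,j_{!*}\rho[n])=\langle\cet(\rho',\rho),c_{n-1}(U)\rangle .$$
If $U=X$ has Euler characteristic $\chi$, then
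$L^*(X,\rho[n])=q^{r\chi/2}\langle\rho^*\cet,c_{n-1}(X)\rangle$.
\end{Corollary}

\begin{proof}
Middle extension is \'etale local, so we have a matched pair with $\cF=\ell[n]$.
For the last claim, compare $\rho$ with $(\ell\oplus\ell(n))^r$. This comes from
$k$, so its class $\cet$ vanishes. Its $L^*$ is
$\det(-\mathrm F|R\Gamma(X_{\bar k},\ell))^r=q^{nr\chi/2}$.
\end{proof}

\begin{Corollary}
Let $X$ be connected, smooth and projective of even dimension $n$, and let
$\cF=\ell(\frac n2)[n]$. For a quadratic space $W$ over $\ell$ and
$\rho:\pi_1(X)\to\SO(W)$,
$$L^*(X,\cF\otimes\rho)=L^*(X,\cF\otimes W)\cdot\langle\sn\circ\rho,c_n(X)\rangle .$$
\end{Corollary}

\begin{proof}
For $p$ odd we must show that $\int w\,c_{n-1}=0$ on $X_{\bar k}$, where
$w=w_2(\rho)$ and $c_i=c_i(X)$. We may take $n\ge2$. Apply Wu's formula
$\int\Sq^2y=\int c_1y$ \cite{Ur} to $y=wc_{n-2}$. Since $n$ is even,
$\Sq^2c_{n-2}=c_1c_{n-2}+c_{n-1}$. We get $\int wc_{n-1}=\int w^2c_{n-2}$. Now
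$w^2=c_2(\rho)$ lifts to a $2$-adic class which comes from a finite group, and so
is torsion. Hence the integral vanishes.
\end{proof}

\section{The deformation}\label{deformation}

Until \S\ref{char2} we are in the setting of Theorem \ref{general}. Let $k'$ be
the perfect closure of the rational function field $k(\xi)$, and let
$k''=k'(\sqrt\xi)$. We extend scalars to $k'$. Objects are described in
coordinates over $k''$, where conjugation exchanges the indices $1$ and $2$.

\subsection{Transversality}\label{transv}

Embed $X$ in $M=\PP^N$, with $N\ge4$, so that \emph{$\cO(1)|_X$ is a square}. Let
$C\subset T^*M$ be the singular support of $\cK$. It has pure dimension $N$
\cite{Be}. It is also the singular support of $\cK'$ and, over $U$, of $\cF$.

A map $\lambda:Y\to M$ from a smooth scheme is \emph{transversal} at $y$ if
$d\lambda_y$ kills no nonzero covector of $C$. If it is transversal everywhere,
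then $\lambda^!\cK=\lambda^*\cK\otimes\lambda^!\ell$
\cite[Proposition 8.13]{Sa1}. Call a smooth map $g:Y\to Y'$
\emph{noncharacteristic} at $y$ if the restriction of $\lambda$ to the fibre of $g$
is transversal at $y$. This is an open condition, and by the defining property of
$C$ it implies that $g$ is ULA for $\lambda^*\cK$ near $y$.

A general hyperplane is transversal, because the image of $\PP(C)$ in the dual
projective space has dimension less than $N$. By iteration, a general linear
subspace $B$ is transversal and has $\dim C|_B\le\dim B$; that is, it is
\emph{properly} transversal. Let $c>0$ be its codimension. Then $\cK|_B[-c]$ is
perverse and its formation commutes with duality, since $*$- and $!$-restriction
have perverse amplitudes $[-c,0]$ and $[0,c]$. Moreover $CC(\cF|_B)$ is, up to sign,
the pullback of $CC\cF$ \cite[Theorem 7.6]{Sa1}. Its Segre class is therefore a
multiple of the hyperplane class, and so
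\begin{equation}\label{even}
cc(\cF|_B)\in2\,CH_*(U)\quad\text{over the field of definition of $B$.}
\end{equation}

\subsection{Two conjugate pencils}

Choose linear forms $x_1,y_1$ over $k''$, with conjugates $x_2,y_2$. Put
$$H_i=\{y_i=0\},\qquad A_i=\{x_i=y_i=0\},\qquad M^\circ=M-H_1-H_2 .$$
The nine subspaces $B_1\cap B_2$ with $B_i\in\{M,H_i,A_i\}$ will be called
\emph{flats}. Conjugate pairs are Zariski dense among all pairs, since $k'$ is
infinite. So we may assume that the four forms are independent and that every flat
is properly transversal.

Let $Q$, $V$, $T$ be the restrictions of scalars from $k''$ to $k'$ of $\PP^1$,
$\A^1$, $\mathbf G_m$. Use coordinates $(z_1,z_2)$ on $Q$ and $(r_1,r_2)$ on $V$,
and let $o=(\infty,\infty)\in Q$. The equations $x_i=z_iy_i$ define
$\tilde M\subset M\times Q$, with projections
$$b:\tilde M\to M,\qquad f=(f_1,f_2):\tilde M\to Q .$$
The map $f$ is a $\PP^{N-2}$-bundle, and $b$ is the blow-up along $A_1$ and $A_2$.

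Let $P=T/\mathbf G_m$. It is the line $\PP(V)$ with one closed point removed, and
that point has residue field $k''$. For a point $u=r_2/r_1$ of $P$, the function
$\phi_u=z_1+uz_2$ is a smooth map $Q-\{o\}\to\PP^1$. Let $Z\subset\tilde M\times P$
be the set of $(m,u)$ such that $f(m)\ne o$ and $\phi_uf$ fails to be
noncharacteristic at $m$.

\begin{Lemma}\label{geometry}
The map $b$ is transversal, $f$ is noncharacteristic along $f^{-1}(o)$, and $f_i$
is noncharacteristic along $f_i^{-1}(\infty)$. The set $Z$ is closed and lies in
$M^\circ\times P$, and $\pi:Z\to P$ is finite.
\end{Lemma}

\begin{proof}
Let $B(m)$ be the smallest flat containing $b(m)$. A smooth subscheme of $\tilde M$
is transversal at $m$ if the image of its tangent space contains that of $B(m)$.
This holds for $\tilde M$ and for $f^{-1}(o)\simeq H_1\cap H_2$. It holds for
$f_1^{-1}(\infty)$, which is the blow-up of $H_1$ along $H_1\cap A_2$, and likewise
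for $f_2^{-1}(\infty)$. This proves the first sentence. It follows that $Z$ avoids
a neighbourhood of $f^{-1}(o)\times P$, so that $Z$ is closed. It also follows that
$z_1,z_2$ are finite on $Z$.

Suppose that $z_1,z_2$ are finite at $m$ and that $b(m)\notin M^\circ$. Then $B(m)$
is $A_1$, $A_2$ or $A_1\cap A_2$. Near $m$, its preimage is the product of $B(m)$
with one or both coordinate lines. So every tangent vector to $B(m)$ has a lift
killed by $d\phi_u$, and $(m,u)\notin Z$. Thus $Z\subset M^\circ\times P$. The map
$\pi$ is proper and affine, hence finite.
\end{proof}

\subsection{The local systems $E$ and $E'$}

Fix a nontrivial character $\psi:\F_p\to\Lambda^\times$. Let $\bar\cL(r,z)$ be the
extension by zero of $\cL_\psi(rz)$ from $\A^1\times\A^1$ to $\PP^1\times\PP^1$.
It is ULA over $r\in\PP^1-\{0\}$. For $z\ne\infty$ this is \cite[1.3.1.2]{La}. The
vanishing cycles at $z=\infty$ are then zero as well, because every fibre with
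$r\ne0$ has zero cohomology.

Let $\bar T\to P$ be the line bundle obtained from $T\to P$ by adding to each
fibre the point $r_1=r_2=\infty$. Write $v:T\to\bar T$ for the inclusion and
$i:P\to\bar T$ for the added section. Let $\cL^\pm$ be the extension by zero of
$\cL_\psi(\pm(r_1z_1+r_2z_2))$ to $Q\times\bar T$, and put
$$\cN^\pm=b^*\cK\otimes f^*\cL^\pm,\qquad\cM^\pm=Rb_*f^*\cL^\pm .$$
Then $Rb_*\cN^\pm=\cK\otimes\cM^\pm$. By proper base change, $\cM^\pm$ vanishes
outside $M^\circ\times T$.

\begin{Lemma}\label{family}
\begin{itemize}
\item[(i)] $\cN^\pm$ is ULA over $\bar T$ outside the subset
$Z\subset\tilde M\times i(P)$.
\item[(ii)] Its direct image on $T$ is a local system $\cW^\pm$ in degree $0$, and
the cup product $\cW^+\otimes\cW^-\to\Lambda$ is perfect.
\item[(iii)] For a henselian trait mapping to $V$ with generic point in $T$, the
nearby cycles satisfy $\Psi(\cK\otimes\cM^\pm)=\cK\otimes\Psi\cM^\pm$.
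\end{itemize}
\end{Lemma}

\begin{proof}
Suppose $g:Y\to Y'$ is ULA for a complex $A$. Then $A\otimes g^*(-)$ commutes with
direct images along morphisms of finite type to $Y'$ \cite[Proposition 2.1]{LZ}. By
passage to the limit it commutes with nearby cycles, and it preserves the property
of being ULA over a base.

(i) Near $f^{-1}(o)$ apply this to $g=f\times\mathrm{id}$. Here $\cL^\pm$ is ULA,
as an exterior product of ULA sheaves. At the other points outside $Z\times_P\bar T$,
apply it to the family of maps $\phi_uf$, using
$\cL^\pm=\bar\cL(\pm r_1,\phi_u)$. At points of $Z\times_PT$ the sheaf $\cL^\pm$ is
locally constant.

(iii) Work locally on $Q$. Near $o$ take $g=f$. Near a point with
$z_1=\infty\ne z_2$, the factor $\cL_\psi(\pm r_2z_2)$ is locally constant over the
whole trait, and we take $g=f_1$. The case $z_2=\infty\ne z_1$ is symmetric.
Elsewhere both factors are locally constant. This gives
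$\Psi\cN^\pm=b^*\cK\otimes f^*\Psi\cL^\pm$. Now apply $Rb_*$.

(ii) Local constancy follows from (i). Over a point of $T$, the $!$- and
$*$-extensions of $\cL^\pm$ from $\A^2$ to $Q$ agree. By the local argument of
(iii), the same holds for $\cN^\pm$. Also $b^*\cK$ is self-dual, since $b$ is
transversal. So $\cN^+$ and $\cN^-$ are fibrewise dual. Their cohomology is the
compactly supported cohomology of perverse sheaves on the affine scheme $M^\circ$.
It therefore lies in degrees $\ge0$, and by duality in degree $0$.
\end{proof}

Let $\iota$ act on $V$ by $-1$; it exchanges $\cL^+$ and $\cL^-$. Since
$\sigma\psi(x)=\psi(\#\ell\cdot x)$, the sheaves $\cL^\pm$ are semilinearly
equivariant for an action of $\sigma$ on $V$ by the scalar
$(\#\ell)^{\pm1}\in\F_p^\times$. (The sign depends on conventions and plays no role.)
So $\Delta$ acts on $V$, $T$ and $\bar T$, and trivially on $P$. We obtain a
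$\Delta$-equivariant orthogonal local system on $T$,
$$E=\cW^+\oplus\cW^-,\qquad(x,y)\mapsto\langle x,y\rangle .$$
Define $E'$ from $\cK'$ in the same way.

\subsection{The cohomology of $T$}

Let $h=c_1(\cO_P(1))$, so that $h^2=0$.

\begin{Lemma}\label{cohT}
\begin{itemize}
\item[(i)] $H^*_\Delta(T)$ is free over $\HH^*(P)$ with basis $1,a$, and
$a^2=\kappa a+h+e$.
\item[(ii)] Let $x_0\in\HH^*(k')$ and $x_1\in\HH^*(k)$. If $x_0+hx_1=0$ in
$\HH^*(P)$, then $x_1=0$.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) The scheme $T$ is the complement of the zero section in $\cO_P(-1)$, on which
$\iota$ and $\sigma$ act by $-1$ and $(\#\ell)^{\pm1}$. By the Kummer sequence the
equivariant first Chern class is $h+(a^2+\kappa a)+e$. This is monic in $a$, so the
Gysin sequence gives the claim.

(ii) On $\PP(V)$ the class $x_0+hx_1$ is the Gysin image of a class
$y\in\HH^*(k'')$ on the missing point. Pushing forward to $k'$ gives
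$x_1=\mathrm{cor}(y)$. Since $\xi$ is a square in $k''$, we get $(\xi)\cup x_1=0$.
The residue of this class at $\xi=0$ is $x_1$.
\end{proof}

\section{Proof of Theorem \ref{general}: reduction to two steps}

\subsection{The class $\gamma$}

Let $\cG=j_!\SL(\rho\otimes\Lambda)$. Let $\sigma$ act on the coefficients, and let
$\iota$ act by $g\mapsto g^\dagger$, the inverse of the adjoint. The subgroup $j_!G$
is fixed by $\Delta$, so $\cP$ induces a $\Delta$-equivariant $\cG$-torsor
$\cP_\Lambda$. A section $g$ of $\cP_\Lambda$ gives an isomorphism
$\cK\otimes\Lambda\to\cK'\otimes\Lambda$, and $g\otimes g^\dagger$ respects the
pairings. Since $\cH_4\cG=j_!\F_2$, Lemma \ref{primary} gives a class of degree four
$$\gamma=\gamma(\cP_\Lambda)\in\HH^*_c(U)[a].$$

\begin{Lemma}\label{gamma}
In the symplectic case $\gamma=c_2(\rho',\rho)$. In the orthogonal case
$\gamma=\delta^2+(a+\nu)\Sq^1\delta+a^2\delta$.
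\end{Lemma}

\begin{proof}
By \S\ref{supports} it suffices to prove these identities without supports, for the
universal $G$-torsor over $U$. In the symplectic case apply Lemma \ref{primary} to
$\Sp(\rho\otimes\Lambda)$ and the class $c_2$. In the orthogonal case
$\SL(\rho\otimes\Lambda)$ acts equivariantly on $I(\rho)$ by $(g,g^\dagger)$. On
stalks, the class $w_4$ of this action is $c_2$. So Lemma \ref{primary} gives
$\gamma=w_4(I(\rho'-\rho))$, and we apply Lemma \ref{double}.
\end{proof}

\subsection{The two steps}

We compute the classes of $E$ and $E'$ in $H^*_\Delta(T)$ twice.

\begin{itemize}
\item[-] \emph{Step A} (near the origin, \S\ref{stepA}). There is a complex $\cR$ on
$M$ over $k'$, with a symmetric pairing into $\ell$, such that
$(\cK\otimes\cR,\cK'\otimes\cR)$ is a matched pair. Its support has smaller
dimension than that of $\cK$, and $cc(\cF\otimes\cR)$ is divisible by $2$. The
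local system $E$ has the same rank and Stiefel--Whitney classes as
$I(H(\cK)+H(\cK\otimes\cR))$, and likewise for $E'$.
\item[-] \emph{Step B} (near infinity, \S\ref{stepB}). $E$ and $E'$ have the same
rank and the same $w_1,w_2,w_3$, and
$$w_4(E')-w_4(E)=\langle\gamma,cc_0\cF\rangle+h\langle\gamma,cc_1\cF\rangle .$$
\end{itemize}

\subsection{The two steps imply the theorem}

We use induction on the dimension of the support of $\cK$, for all perfect fields at
once. The case of empty support is trivial. By induction,
$\Theta_1=H(\cK'\otimes\cR)-H(\cK\otimes\cR)$ has rank $0$ and $w_1=w_2=0$. So
$\Theta_2=\Theta+\Theta_1$ has the same rank, $w_1$ and $w_2$ as $\Theta$.

By the two steps, $\Theta_2$ has rank $0$ and $w_2(I\Theta_2)=0$ on $T$. The
coefficient of $a$ in Lemma \ref{double} shows that $w_1(\Theta)$ vanishes on $P$.
Multiplying by $h$ and using Lemma \ref{cohT}(ii), we get $w_1(\Theta)=0$. With
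$D=w_2(\Theta)$, the two steps now give
$$D^2+(a+\nu)\Sq^1D+a^2D=\langle\gamma,cc_0\cF\rangle+h\langle\gamma,cc_1\cF\rangle .$$
Substitute $a^2=\kappa a+h+e$, and take the coefficient of $1$ in the basis $1,a$.
Each side then has the form $x_0+hx_1$ with $x_0,x_1\in\HH^*(k)$. On the left
$x_1=D$. On the right, by Lemma \ref{gamma}, $x_1$ is
$$\langle c_2(\rho',\rho),cc_1\cF\rangle\qquad\text{or}\qquad
\langle\delta,cc_0\cF\rangle+\langle\delta^2+\nu\Sq^1\delta+e\delta,cc_1\cF\rangle .$$
Lemma \ref{cohT}(ii) finishes the proof. \qed

\section{Proof of Theorem \ref{general}: Step A}\label{stepA}

\subsection{Nearby cycles of the kernel}\label{kernel}

Let $\Xi$ be the nearby cycles of $\bar\cL(r,z)$ at $r=0$. On $\A^1$ it is the
constant sheaf. Since $R\Gamma(\PP^1,\Xi)=0$, its stalk at $\infty$ is
$R\Gamma_c(\A^1,\Lambda)[1]=\Lambda(-1)[-1]$. So inertia acts trivially on the
cohomology sheaves of $\Xi$, and unipotently on $\Xi$.

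Nearby cycles over a trait commute with duality, preserve perversity and satisfy the
K\"unneth formula \cite[4.2, 4.5, 4.7]{Il2}. At the generic point of the axis $r_1=0$
we get $\Psi\cL^\pm=\Xi\boxtimes\bar\cL(\pm r_2,z_2)$. By Lemma \ref{family}(iii),
$E$ has unipotent monodromy along this axis, and likewise along the other.

Let $S$ be the henselization of the line $r_1=r_2$ at the origin. It is defined over
$k'$ and stable under $\Delta$. Over $S$ we have
$$\cS^\pm:=\Psi\cM^\pm=Rb_*f^*(\Xi\boxtimes\Xi).$$
The complexes $\cM^\pm[N]$ are fibrewise perverse, since $M^\circ$ is affine. Their
pairing is perfect by the proof of Lemma \ref{family}(ii), applied to the constant
sheaf. So $\cS^\pm[N]$ is perverse and $\cS^+\otimes\cS^-\to\Lambda$ is perfect.
Inertia acts unipotently. In the geometric Grothendieck group, $\Xi$ is a combination
of the constant sheaves on $\PP^1$ and on $\infty$. Hence $\cS^\pm$ is a combination
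of constant sheaves on flats. Its geometric constituents are therefore of the form
$\Lambda_B[-\mathrm{codim}\,B]$, with $B$ a flat. The flat $M$ occurs once, because
$\cS^\pm=\Lambda$ on $M^\circ$.

\subsection{Reduction to the diagonal}

Let $T_0$ be the preimage of $T$ in the henselization of $V$ at the origin. The
geometric cohomology of both $T$ and $T_0$ is the exterior algebra on the classes of
$r_1,r_2$. Hence $H^*_\Delta(T)=H^*_\Delta(T_0)$.

Unipotent elements have order a power of $\ell_0=\mathrm{char}\,\ell$, so $E$ is tame
along the axes. By Abhyankar's lemma, $E|_{T_0}$ comes from a representation of an
extension $\Pi$ of $G_{k'}\times\Delta$ by $\Z_{\ell_0}(1)^2$. Restriction to the
generic point of $S$ corresponds to a subgroup $\Pi_S$, which is an extension of
$G_{k'}\times\Delta$ by $\Z_{\ell_0}(1)$. Since $\ell_0$ is odd,
$$H^*(G_{k'}\times\Delta)=H^*(\Pi)=H^*(\Pi_S).$$
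So it is enough to compute $[E]$ in $GW(\Pi_S)$. By Lemma \ref{family}(iii) and proper
base change, $[E]=H(\cK\otimes\cS)$, where $\cS=\cS^+\oplus\cS^-$.

\subsection{Construction of $\cR$}

Work in the finite length category of shifted perverse sheaves with a $\Pi_S$-action
and a decomposition into $\pm$ parts, which are exchanged through
$\Pi_S\to\langle\iota\rangle$. Choose a maximal isotropic subobject $\cJ\subset\cS$.
In $\cJ^\perp/\cJ$ every subobject meets its orthogonal trivially, so $\cJ^\perp/\cJ$
is semisimple. Put $\cS_0=\cJ^\perp/\cJ\oplus\hyp(\cJ^{\mathrm{ss}})$.

Inertia is a normal subgroup acting through an $\ell_0$-group, so it acts trivially on
the semisimple object $\cS_0$. Thus $\cS_0$ carries an action of $G_{k'}\times\Delta$.
The element $\iota$ identifies $\cS_0^-$ with $\cS_0^+$, and turns the pairing into a
symmetric pairing on $\cS^+_0$. The actions of $G_{k'}$ and $\sigma$ descend this object
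to $k'$ and to $\ell$. Its only constituent with full support is the constant sheaf with
its standard pairing, and this splits off orthogonally. Hence
$$\cS_0=I(\ell\oplus\cR),$$
where the geometric constituents of $\cR$ are the $\ell_B[-\mathrm{codim}\,B]$ for flats
$B\ne M$.

By \S\ref{transv}, tensoring with $\cK$, $\cK'$ or $\cF$ takes complexes with such
constituents to perverse sheaves, and takes perfect pairings to perfect pairings. So
$(\cK\otimes\cR,\cK'\otimes\cR)$ is a matched pair, with support of smaller dimension.
Conjugate flats occur in $\cR$ with the same multiplicity. So \eqref{even}, with
push-forward from $k''$ for conjugate pairs, shows that $cc(\cF\otimes\cR)$ is divisible
by $2$. Finally, Lemma \ref{reduce} gives
$$[E]=H(\cK\otimes\cS)=H(\cK\otimes\cS_0)=I\bigl(H(\cK)+H(\cK\otimes\cR)\bigr).$$
The same holds for $E'$, with the same $\cR$. This proves Step A. \qed

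\section{Proof of Theorem \ref{general}: Step B}\label{stepB}

\subsection{Stationary phase in the family}\label{phase}

We keep the names $\cG$ and $\cP_\Lambda$ for their pullbacks to $Z$. As $\pi$ is
finite, $\pi_*\cP_\Lambda$ is a torsor under $\pi_*\cG$. The stalk of $\pi_*\cG$ at $u$
is $\prod_{z\in Z_u}\cG_z$.

\begin{Lemma}\label{local}
There is a $\Delta$-equivariant homomorphism $\pi_*\cG\to i^*v_*\mathrm O(E)$, and a
compatible equivariant map $\pi_*\cP_\Lambda\to i^*v_*\Isom(E,E')$.
\end{Lemma}

\begin{proof}
Let $u$ be a geometric point of $P$, and let $\bar\eta$ be a geometric generic point of
the strict localization $\bar T_{(u)}$. Restrict $\cN^\pm$ to $\tilde M_{\bar\eta}$, push
it forward to $\tilde M\times\bar T_{(u)}$, and restrict to $\tilde M_u$. Call the result
$\Psi^\pm_u$. By proper base change its cohomology is $\cW^\pm_{\bar\eta}$. Since
$\cN^\pm$ vanishes on $\tilde M_u$, Lemma \ref{family}(i) shows that $\Psi^\pm_u$ is
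supported on $Z_u$. Restriction to the Milnor fibres therefore gives
\begin{equation}\label{decomp}
\cW^\pm_{\bar\eta}=\bigoplus_{z\in Z_u}\cW^\pm_z,\qquad
\cW^\pm_z=R\Gamma\bigl((\tilde M\times\bar T)_{(z)}\times_{\bar T_{(u)}}\bar\eta,\ \cN^\pm\bigr).
\end{equation}
The cup product is induced by $\Psi_u^+\otimes\Psi_u^-\to\Lambda(N)[2N]$ and the trace on
$\tilde M_u$. So it is a sum of pairings $\cW_z^+\otimes\cW_z^-\to\Lambda$. Each of these
depends only on $\cK$ and its pairing over the strict localization at $z$.

Now let $(g_z)\in\prod_z\cP_{\Lambda,z}$. Apply $g_z$ to $\cW^+_z$ and $g_z^\dagger$ to
$\cW_z^-$. This is an isometry $E_{\bar\eta}\to E'_{\bar\eta}$. It commutes with the Galois
group of $\bar\eta$ over $\bar T_{(u)}$, so it is an element of $(v_*\Isom(E,E'))_u$. Taking
$\cK'=\cK$ gives the homomorphism on stalks.

It remains to see that these maps come from maps of sheaves on the curve $P$. The
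specialization maps of the targets are injective. So we need only check Galois equivariance
at the geometric generic point $u'$, which holds by transport of structure, and
compatibility with specialization from $u'$ to a closed point $u$. Each $z'\in Z_{u'}$
specializes to a unique $z\in Z_u$. The Milnor fibre at $z'$ maps to that at $z$, so the
projection to $\cW^\pm_{z'}$ factors through $\cW^\pm_z$. Hence
\begin{equation}\label{specialize}
\cW^\pm_z=\bigoplus_{z'\rightsquigarrow z}\cW^\pm_{z'},
\end{equation}
compatibly with isomorphisms of sheaves defined near $z$. This is the required
compatibility. Equivariance for $\Delta$ is again transport of structure.
\end{proof}

\subsection{The cycle of critical points}

Over $M^\circ\cap U$, intersect the family of differentials $d(\phi_uf)$ with $CC\cF$. The
intersection lies in $Z$, so it is proper. It gives a $1$-cycle $\Gamma$ on $U\times P$,
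supported on $Z$.

\begin{Lemma}\label{rank}
If $z\in Z_u$ lies over $U$, then $\cW^+_z=\cA_z\otimes\rho_z$, with $\cG_z$ acting through
the second factor. Modulo $2$, $\dim\cA_z$ is the multiplicity of $z$ in the fibre $\Gamma_u$.
\end{Lemma}

\begin{proof}
Define $\cA_z$ as in \eqref{decomp}, with $\cF$ in place of $\cK$. The first claim is then
clear. By \eqref{specialize} and conservation of number, we may assume that $u$ is generic.
We work over an algebraic closure of its residue field.

The point $z$ is an isolated characteristic point of $\phi=\phi_uf$. So the direct image
$A=R\phi_{(z)*}\cF$ along the map of strict localizations is constructible, and its
formation commutes with base change \cite[Proposition 2.8]{Sa1}. By the projection formula,
$\cA_z$ is the stalk at $\phi(z)$ of the nearby cycles of $A\otimes\bar\cL(r_1,\cdot)$ at
$r_1=\infty$. This is Laumon's local Fourier transform. Up to sign its dimension is the total
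dimension of the vanishing cycles of $A$ \cite[2.4.3]{La}, which are those of $\cF$ at $z$.
By the Milnor formula \cite[Theorem 5.9]{Sa1}, this is $\pm(CC\cF,d\phi)_z$.
\end{proof}

\begin{Lemma}\label{cycle}
In $CH_1(U\times P)/2$ we have $\Gamma=cc_0\cF\times P+h\cap(cc_1\cF\times P)$.
\end{Lemma}

\begin{proof}
We use the refined Gysin maps of \cite{Fu}. Let $\tilde C=db_*\,b^!CC\cF$, a conical cycle on
$T^*\tilde M$ over $b^{-1}U$. Its Segre class is $b^!s(CC\cF)$. So
$b_*cc(\tilde C)=b_*c(T^*\tilde M)\cap s(CC\cF)$. Both $b_*c(T^*\tilde M)$ and $c(T^*M)$ are
polynomials in the hyperplane class with constant term $1$, and that class is even on $X$.
Hence
\begin{equation}\label{blowup}
b_*cc(\tilde C)\equiv cc\,\cF\pmod2 .
\end{equation}

Let $Q_\infty$ be the divisor $\{z_1=\infty\}+\{z_2=\infty\}$, and put
$J=\cO(2Q_\infty)\boxtimes\cO_P(1)$. The form $\alpha=r_1dz_1+r_2dz_2$ is a section of
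$T^*Q\otimes J$ over $Q\times P$. By the formula for the Segre class of a twisted cone, the
intersection of $f^*\alpha$ with $\tilde C\otimes J$ has class
\begin{equation}\label{total}
\sum_n c_1(J)^n\cap(cc_n\tilde C\times P)\equiv
cc_0\tilde C\times P+h\cap(cc_1\tilde C\times P)\pmod 2 .
\end{equation}

Away from $o$, the form $\alpha$ spans the same line as $d\phi_u$. So the intersection is the
sum of $\Gamma$ and a disjoint part lying over $o$. Near $f^{-1}(o)$ the subbundle $f^*T^*Q$
meets $\tilde C$ only in the zero section, by Lemma \ref{geometry}. Intersecting first with
this subbundle therefore gives a class $\zeta$ on the zero section. The part over $o$ is the
refined pullback of $\zeta$ to the zero scheme of $\alpha$. In the coordinates $t_i=1/z_i$
this scheme is $\{t_1^2=t_2^2=0\}\subset Q$, whose cycle is $4[o]$. As $Q$ is smooth, the
pullback depends only on this cycle \cite[\S8.1]{Fu}, so it is divisible by $4$. The lemma now
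follows from \eqref{blowup} and \eqref{total}.
\end{proof}

\subsection{End of Step B}

By Lemma \ref{local}, $E$ and $E'$ have the same rank, and $v_*\Isom(E,E')$ is a torsor under
$v_*\mathrm O(E)$. Its restriction to $P$ is induced from $\pi_*\cP_\Lambda$.

View $w_n$ as a class on the equivariant classifying topos of $\mathrm O(E)$. By \eqref{BG} and
adjunction, it is also a class for $v_*\mathrm O(E)$ with coefficients in $Rv_*\F_2$. Restrict
it to $P$, and then to $\pi_*\cG$. We get a class with coefficients in $i^*Rv_*\F_2$.

The cohomology sheaves of $Rv_*\F_2$ are $\F_2$ and $i_*\F_2$, and $\bar T\to P$ is a line
bundle. So restriction is an isomorphism
$$H^*_\Delta(T)=H^*_\Delta(\bar T,Rv_*\F_2)\simeq H^*_\Delta(P,i^*Rv_*\F_2),$$
under which $\F_2\to i^*Rv_*\F_2$ induces pullback from $P$ to $T$. The values of our class on
$\pi_*\cP_\Lambda$ and on the trivial torsor are $w_n(E')$ and $w_n(E)$.

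Now apply Lemma \ref{primary}. It gives $w_n(E')=w_n(E)$ for $n\le3$. By the K\"unneth formula,
$\cH_4(\pi_*\cG)=\pi_*(j_!\F_2|_Z)$. By naturality for $\pi^*\pi_*\cG\to\cG$, the class
$\gamma(\pi_*\cP_\Lambda)$ is the pullback of $\gamma$ to $Z$. Hence $w_4(E')-w_4(E)$ is the image
of $\gamma|_Z$ under a map of sheaves
$$\tau:\pi_*(j_!\F_2|_Z)\longrightarrow\F_2,$$
which we compute on stalks. For $z$ over $U$, the group $\cG_z=\SL(\rho_z\otimes\Lambda)$ acts on
$E_{\bar\eta}$ by the sum of $\hyp(\cA_z\otimes\rho_z)$ and a trivial representation. Its class
$w_4$ is $(\dim\cA_z)\,c_2$. By Lemma \ref{rank}, $\tau$ is thus the trace map of the cycle $\Gamma$.

It follows that $w_4(E')-w_4(E)$ is obtained by letting $\Gamma$ act on $\gamma$ as a
correspondence from $U$ to $P$. This action depends only on the class of $\Gamma$ in
$CH_1(U\times P)/2$. By Lemma \ref{cycle} it sends $\gamma$ to
$\langle\gamma,cc_0\cF\rangle+h\langle\gamma,cc_1\cF\rangle$. This proves Step B, and with it
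Theorem \ref{general}. \qed

\section{Proof of Theorem \ref{main} in characteristic two}\label{char2}

Let $k$ be finite of characteristic $2$. We use induction on the dimension of the support. In
\S\ref{deformation}, take for $k'$ the union of the extensions of $k$ of odd degree, and for $k''$
its quadratic extension. The chosen pencils descend to a finite level. By \eqref{Lsn}, the theorem
is an identity of ranks, discriminants and quadratic characters of $G_k$. These are detected over
an extension of odd degree, so we may assume $k'=k$.

Now $\psi$ takes the values $\pm1$. So $\cW=\cW^+=\cW^-$ is itself an orthogonal local system over
$\ell$, and $\Delta$ is not needed. Lemmas \ref{geometry}, \ref{family}, \ref{rank} and \ref{cycle},
and the arguments of \S\ref{kernel} and \S\ref{phase}, do not use that $p$ is odd. Restrict $\cW$ and
its analogue $\cW'$ to the line $r_1=r_2$ in $T$. This is a copy of $\mathbf G_m$, lying over a
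rational point $u$ of $P$. Let $\vartheta$ be the ratio of the characters $(\det,\sn)$ of $\cW'$ and of
$\cW$.

\emph{At $0$.} Inertia acts unipotently, so $\vartheta$ is unramified. The construction of
\S\ref{stepA}, applied to the symmetric object $\cS^+$, gives $[\cW]=H(\cK)+H(\cK\otimes\cR)$ on the
decomposition group, and likewise for $\cW'$. By induction the two terms involving $\cR$ have the same
rank, discriminant, determinant and spinor norm.

\emph{At $\infty$.} By \S\ref{phase}, on the decomposition group $\cW'$ is the twist of $\cW$ by the
unramified torsor $\prod_{z\in Z_u}\cP_z$. So the ranks and discriminants agree, and $\vartheta$ is
unramified. For $z$ over $U$, the group $G_z$ acts on $\cA_z\otimes\rho_z$ with determinant $1$. In the
symplectic case its spinor norm is trivial, because $G_z$ is generated by elements of odd order. In the
orthogonal case, diagonalizing the form on $\cA_z$ shows that its spinor norm is $\sn^{\dim\cA_z}$. So
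by Lemma \ref{rank} the value of $\vartheta$ on Frobenius is $(1,1)$ in the symplectic case, and
$(1,\langle\sn(\rho',\rho),\Gamma_u\rangle)$ in the orthogonal case. By Lemma \ref{cycle},
$\Gamma_u\equiv cc_0\cF$ modulo $2$.

Thus $\vartheta$ is a character of $\pi_1(\PP^1_k)=G_k$. Equating its values at $0$ and $\infty$ proves
the theorem. \qed

\begin{thebibliography}{UYZ}

\bibitem[AV]{AV} A.~Abdurrahman and A.~Venkatesh, \emph{Symplectic $L$-functions and symplectic
Reidemeister torsion (mod squares)}, Invent. Math. (2025), 717--839; arXiv:2303.13436.

\bibitem[At]{At} M.~Atiyah, \emph{$K$-theory and reality}, Quart. J. Math. 17 (1966).

\bibitem[AD]{AD} M.~Atiyah and J.~Dupont, \emph{Vector fields with finite singularities}, Acta Math.
128 (1972).

\bibitem[Be]{Be} A.~Beilinson, \emph{Constructible sheaves are holonomic}, Selecta Math. 22 (2016).

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque
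100 (1982).

\bibitem[EJ]{EJ} A.-S.~Elsenhans and J.~Jahnel, \emph{On the characteristic polynomial of the Frobenius
on \'etale cohomology}, Duke Math. J. 164 (2015).

\bibitem[EKV]{EKV} H.~Esnault, B.~Kahn and E.~Viehweg, \emph{Coverings with odd ramification and
Stiefel--Whitney classes}, J. Reine Angew. Math. 441 (1993).

\bibitem[FM]{FM} E.~Friedlander and G.~Mislin, \emph{Cohomology of classifying spaces of complex Lie
groups and related discrete groups}, Comment. Math. Helv. 59 (1984).

\bibitem[Fu]{Fu} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[Gu]{Gu} Q.~Guignard, \emph{Geometric local $\varepsilon$-factors in higher dimensions},
arXiv:1908.05888.

\bibitem[Il1]{Il1} L.~Illusie, \emph{Th\'eorie de Brauer et caract\'eristique d'Euler--Poincar\'e
(d'apr\`es P.~Deligne)}, Ast\'erisque 82--83 (1981).

\bibitem[Il2]{Il2} L.~Illusie, \emph{Autour du th\'eor\`eme de monodromie locale}, Ast\'erisque 223
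(1994).

\bibitem[Ja]{Ja} J.~F.~Jardine, \emph{Universal Hasse--Witt classes}, Contemp. Math. 83 (1989).

\bibitem[La]{La} G.~Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et
conjecture de Weil}, Publ. Math. IH\'ES 65 (1987).

\bibitem[LZ]{LZ} Q.~Lu and W.~Zheng, \emph{Categorical traces and a relative Lefschetz--Verdier
formula}, Forum Math. Sigma 10 (2022).

\bibitem[Sa1]{Sa1} T.~Saito, \emph{The characteristic cycle and the singular support of a constructible
sheaf}, Invent. Math. 207 (2017), 597--695.

\bibitem[Sa2]{Sa2} T.~Saito, \emph{The second Stiefel--Whitney classes of $\ell$-adic cohomology},
arXiv:1012.1922.

\bibitem[Sig]{Sig} \emph{A signature theorem in positive characteristic}, arXiv:2612.48657.

\bibitem[So]{So} C.~Soul\'e, \emph{$K$-th\'eorie des anneaux d'entiers de corps de nombres et
cohomologie \'etale}, Invent. Math. 55 (1979).

\bibitem[UYZ]{UYZ} N.~Umezaki, E.~Yang and Y.~Zhao, \emph{Characteristic class and the
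$\varepsilon$-factor of an \'etale sheaf}, arXiv:1701.02841.

\bibitem[Ur]{Ur} T.~Urabe, \emph{The bilinear form of the Brauer group of a surface}, Invent. Math.
125 (1996).

\bibitem[Za]{Za} H.~Zassenhaus, \emph{On the spinor norm}, Arch. Math. 13 (1962).

\end{thebibliography}

\end{document}
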